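\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\PP{\mathbb{P}}
\def\I{\mathcal{I}}
\def\J{\mathcal{J}}
\def\K{\mathcal{K}}
\def\OO{\mathcal{O}}
\def\B{\mathcal{B}}
\def\LL{\mathcal{L}}
\def\Sy{\mathcal{S}}
\def\V{\mathcal{V}}
\def\gf{\mathfrak{g}}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\GL}{GL}

\title{On the minimal free resolution of generic subspace arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\PP^d$ be a union of $n$ generic linear spaces of arbitrary dimensions $\le (d-3)/2$, in characteristic zero. For every sufficiently large $n$ we determine all graded Betti numbers of $X$, and with them its Hilbert function and its Castelnuovo-Mumford regularity. This extends the theorem of Hirschowitz and Simpson on the Minimal Resolution Conjecture from points to linear spaces.
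\end{abstract}

\maketitle

\section{Introduction}

The graded Betti numbers of a projective scheme determine its Hilbert function, its Castelnuovo-Mumford regularity, and the number and degrees of its equations. For a generic object one expects them to be as small as the Hilbert polynomial permits. For generic points this is Lorenzini's Minimal Resolution Conjecture \cite{Lor}. It is false in general \cite{EPSW}, but Hirschowitz \& Simpson \cite{HS} proved that it holds in each $\PP^d$ once the number of points is large.

Much less is known for the union $X$ of $n$ generic linear spaces of positive dimension. Hartshorne \& Hirschowitz \cite{HH} found the Hilbert function of generic lines, and Id\`a \cite{Ida} found the number of minimal generators for generic lines in $\PP^3$. Carlini, Catalisano \& Geramita \cite{CCG} conjectured that generic pairwise disjoint linear spaces always have the expected Hilbert function; see \cite{AC} for the difficulties that appear already for planes.

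Most recent work has therefore aimed at bounding the regularity. Derksen \& Sidman \cite{DS} showed that $\reg(X)\le n$ for every arrangement. Conca \& Tsakiris \cite{CT} lowered this to $n-\lfloor n/(2d-1)\rfloor$ for generic arrangements of codimension at least $2$, after discovering that $2d-1$ generic codimension-$2$ spaces have an ideal with a linear resolution. Hong, Huang \& Tsakiris \cite{HHT} then proved that in pure codimension $c$ the regularity lies between two constant multiples of $n^{1/c}$.

Here we compute the whole Betti table, provided that the components have dimension slightly below $d/2$. For linear spaces of dimensions $a_1,\dots,a_n<d$ set
$$P(t)=\binom{t+d}{d}-\sum_{i=1}^n\binom{t+a_i}{a_i},\qquad \alpha=\min\{t\in\mathbb{Z}_{\ge0}: P(t)>0\},$$
$$\chi_p=\sum_{j=0}^{p}(-1)^j\binom{d+1}{p-j}P(\alpha+j)\qquad(0\le p\le d).$$

\begin{theorem}\label{thm:main}
For every $d\ge3$ there is an $n_0$ with the following property. Let $X\subset\PP^d$ be the reduced union of $n\ge n_0$ generic linear spaces of dimensions $a_1,\dots,a_n\le(d-3)/2$, over a field of characteristic zero. Then the minimal free resolution of $I_X$ over the homogeneous coordinate ring $S$ of $\PP^d$ is $0\to F_{d-1}\to\dots\to F_0$, where
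$$F_i=S(-\alpha-i)^{\max\{\chi_i,0\}}\oplus S(-\alpha-i-1)^{\max\{-\chi_{i+1},0\}}.$$
Moreover, $\HF(I_X,t)=\max\{P(t),0\}$ for all $t\ge0$, and
$$\reg(X)=\begin{cases}\alpha&\text{if }P(\alpha-1)=0,\\ \alpha+1&\text{otherwise.}\end{cases}$$
\end{theorem}

As in \cite{HS}, the resolution is read off from an interpolation statement for twisted differential forms.

\begin{theorem}\label{thm:forms}
For every $d\ge 3$ there is a $t_0$ with the following property. Let $X\subset\PP^d$ be a union of any number of generic linear spaces of dimensions $\le(d-3)/2$, in characteristic zero. Then for $t\ge t_0$ and $1\le p\le d$ the restriction map
$$H^0\big(\PP^d,\Omega^p_{\PP^d}(p+t)\big)\longrightarrow H^0\big(X,\Omega^p_{\PP^d}(p+t)|_X\big)$$
is injective or surjective.
\end{theorem}

The proof does not use the Horace method, nor any induction on $d$ or $t$. It rests on a general criterion for maximal rank. Let $M$ be a finite-dimensional irreducible representation of a connected algebraic group $G$. A \emph{family of weight $w$} is an irreducible closed $G$-stable subvariety $\B$ of the Grassmannian of $w$-dimensional subspaces of $M$. A \emph{switch of width $s\ge1$} for $\B$ is an irreducible closed subvariety of $\B\times\B$ that projects onto $\B$, is stable under $G$ and under the exchange of the factors, and whose general point $(B,B')$ satisfies $\dim B/(B\cap B')=s$.

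A \emph{packet} is a family together with a positive integer, its \emph{size}. A \emph{system} is a finite list of packets. To \emph{realize} a system is to choose from the family of each packet as many subspaces, called \emph{members}, as its size prescribes. The system is \emph{defective} if the sum of the members of a general realization is neither direct nor equal to $M$.

\begin{theorem}\label{thm:criterion}
Let $\Sy$ be a system of at most $h$ packets, whose families have weight at most $W$. Suppose that $\ell+1$ of the packets have size at least $m$, and that their families have switches of widths $s_0=1,s_1,\dots,s_\ell$. Set $s_{\ell+1}=2W$. If
$$m\,s_j>32\,hW s_{j+1}\qquad\text{for }j=0,\dots,\ell,$$
then $\Sy$ is not defective.
\end{theorem}

Theorem \ref{thm:criterion} builds on the stationarity argument of \AA dlandsvik \cite{Adl} and Nenashev \cite{Nen}, developed for irreducible representations by Blomenhofer \& Casarotti \cite{BC1,BC2}. That argument gives maximal rank when the dimensions of source and target are far enough apart (Proposition \ref{prp:window}), and says nothing when they are close. Our new step is that a switch turns a defective system into another defective system in which the two dimensions are further apart. Finitely many such steps lead to a contradiction.

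We construct switches by moving linear spaces into the fibers of a rational scroll. The limits are relatives of the sundials of \cite{HH,CT}. The scroll is chosen so that width $1$ occurs, although $\Omega^p$ has rank $\binom dp$.

When all $a_i=0$, Theorem \ref{thm:main} is the theorem of Hirschowitz \& Simpson. Its assertion on the Hilbert function proves the conjecture of \cite{CCG} for large $n$ in the stated range of dimensions. When all $a_i=a$, it gives $\reg(X)\sim(d!\,n/a!)^{1/(d-a)}$, and for $n\ge n_0$ the resolution is linear exactly when $n=\binom{t+d}{d}/\binom{t+a}{a}$ for some $t$. This ratio is an integer whenever $d!$ divides $t$, so there are infinitely many such $n$.

Some lower bound on $n$ is necessary by \cite{EPSW}; we do not make $n_0$ explicit. Our argument does not reach components of dimension $>(d-3)/2$. In particular it leaves open lines in $\PP^3$ and $\PP^4$, and arrangements whose components meet.

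Notation is fixed in \S\ref{section:conventions}, and standard facts are collected in \S\ref{section:preliminaries}. In \S\ref{section:forms} we deduce Theorem \ref{thm:forms} from Theorem \ref{thm:criterion}, which is proved independently in \S\ref{section:criterion}. Theorem \ref{thm:main} follows in \S\ref{section:main}.

\section{Conventions}\label{section:conventions}

The ground field $k$ has characteristic zero. Our statements concern ranks of linear maps at general points, so we may take $k$ algebraically closed. We write $S=k[x_0,\dots,x_d]$, $V=[S]_1$ and $\PP^d=\Proj S$, where $[\,\cdot\,]_t$ is the component of degree $t$ and $\HF(\,\cdot\,,t)$ is its dimension. A closed subscheme $Y$ has ideal sheaf $\I_Y$ and saturated ideal $I_Y$. We set $\reg(Y)=\reg(I_Y)$ and $\beta_{i,j}(I_Y)=\dim[\Tor_i^S(I_Y,k)]_j$.

A system is \emph{dependent} if the sum of the members of a general realization is not direct, and \emph{spanning} if that sum is $M$. Thus defective means dependent and not spanning. The \emph{weight} $w(\Sy)$ of a system is the sum of the dimensions of its members, and its \emph{gap} is
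$$\gamma(\Sy)=|w(\Sy)-\dim M|.$$
A packet whose size is reduced to zero is deleted from the system.

Constants implied by $O(\cdot)$, $\gtrsim$ and $\asymp$ are positive and depend only on $d$, and so does the meaning of ``$t$ is large''.

\section{Preliminaries}\label{section:preliminaries}

\subsection{Twisted Differential Forms}\label{section:forms-prelim}
Fix $1\le p\le d$ and set $E=\Omega^p_{\PP^d}(p)$, a $\GL(V)$-equivariant bundle of rank $\rho=\binom dp$. For $p=d$ we have $E\cong\OO(-1)$. The Koszul complex gives two locally split exact sequences
\begin{gather}
0\to\wedge^{d+1}V\otimes\OO(p-d-1)\to\dots\to\wedge^{p+1}V\otimes\OO(-1)\to E\to0,\label{eq:left}\\
0\to E\to\wedge^pV\otimes\OO\to\wedge^{p-1}V\otimes\OO(1)\to\dots\to\OO(p)\to0.\label{eq:right}
\end{gather}
Let $t\ge d$. By the Borel-Weil-Bott theorem \cite{Bott},
$$M=H^0(\PP^d,E(t))^*$$
is an irreducible representation of $G=\GL(V)$.

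Let $L$ be a linear space of dimension $a$. Restricting \eqref{eq:left} to $L$ shows that $E(t)|_L$ has no higher cohomology, and that all its sections extend to $\PP^d$. Hence
$$\langle L\rangle=H^0(L,E(t)|_L)^*$$
is a subspace of $M$. Its dimension $w_a$ is a polynomial in $t$ with leading term $\rho\,t^a/a!$, and $\dim M=w_d$. As $L$ varies, the subspaces $\langle L\rangle$ form a family $\LL_a$ of weight $w_a$.

\subsection{Vanishing}
Besides Serre vanishing we need its uniform version.

\begin{proposition}[Fujita, {\cite[Theorem 1.4.35]{Laz}}]\label{prp:Fujita}
Let $H$ be an ample divisor and $\mathcal F$ a coherent sheaf on a projective variety. There is an $x_0$ such that $H^i(\mathcal F(xH+D))=0$ for all $i>0$, all $x\ge x_0$ and all nef divisors $D$.
\end{proposition}

\section{Proof of Theorem \ref{thm:forms}}\label{section:forms}

We keep the notation of \S\ref{section:forms-prelim}. Until \S\ref{section:finish} we also fix an integer $a\ge0$ with $2a+3\le d$.

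\subsection{A Scroll}
Let $\pi:\Sigma\to\PP^1$ be the projective bundle whose tautological divisor $H$ satisfies
$$\pi_*\OO_\Sigma(H)=\OO(p)\oplus\OO(p+1)^{a},$$
and let $F$ be the class of a fiber. Since $p\ge1$, the divisor $H$ is very ample and $H-F$ is nef. The variety $\Sigma$ is smooth and $2\dim\Sigma+1\le d$. Thus $d+1$ general sections of $H$ embed $\Sigma$ in $\PP^d$, possibly inside a proper linear subspace. We fix one such embedding, independently of $t$. The fibers of $\pi$ become disjoint linear spaces of dimension $a$.

Let $C\cong\PP^1$ be the section given by the quotient $\OO(p)$. As $p\le d$ and the embedding is general, $V\to H^0(\PP^1,\OO(p))$ is surjective. The kernel $\Omega^1_{\PP^d}(1)|_C$ of $V\otimes\OO_{\PP^1}\to\OO_{\PP^1}(p)$ is therefore $\OO_{\PP^1}(-1)^p\oplus\OO_{\PP^1}^{d-p}$. Taking the $p$-th exterior power gives
\begin{equation}\label{eq:split}
E(t)|_C\cong\bigoplus_{i=1}^{\rho}\OO_{\PP^1}\big(p(t-1)+e_i\big),\qquad e_1=0,\quad 1\le e_i\le p\ \text{ for } i>1.
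\end{equation}
The uniqueness of the smallest summand is what will produce a switch of width $1$.

Let $\J$ be the ideal sheaf of $C$ in $\Sigma$, and let $c_j$ be the number of monomials of degree $j$ in $a$ variables. Then $\J^j/\J^{j+1}\cong\OO_{\PP^1}(j)^{c_j}$. For $x\ge\mu\ge0$ the sheaf $\J^\mu(xH)$ has no higher direct images under $\pi$, and
\begin{equation}\label{eq:push}
\pi_*\big(\J^\mu(xH)\big)=\bigoplus_{j=\mu}^x\OO(px+j)^{c_j}.
\end{equation}

\subsection{Relations among Fibers}
Set $K_0=p(t-1)+1$. For $\kappa\ge0$ take $K=K_0+\kappa$ distinct fibers $L_1,\dots,L_K$, and let
$$R=\Big\{(\lambda_1,\dots,\lambda_K)\in\bigoplus_{i=1}^K\langle L_i\rangle:\ \sum_i\lambda_i=0\text{ in }M\Big\}.$$

\begin{lemma}\label{lem:relations}
Let $t$ be large and $0\le\kappa\le t/2$. Then $s(\kappa)=\dim R$ does not depend on the choice of the fibers. We have $s(0)=0$, $s(1)=1$, and, uniformly in $t$,
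$$s(\kappa)=\frac{\rho\,\kappa^{a+1}}{(a+1)!}+O(\kappa^a)\qquad(\kappa\ge1).$$
\end{lemma}

\begin{proof}
For $0\le\mu\le t-d$ set $\V_\mu=\pi_*(\J^\mu\otimes E(t))$. The sequence \eqref{eq:left} stays exact after tensoring with $\J^\mu(tH)$. It then resolves $\J^\mu\otimes E(t)$ by sums of sheaves $\J^\mu(xH)$ with $x\ge t-d\ge\mu$. Hence $\J^\mu\otimes E(t)$ has no higher direct images, and $\V_\mu$ is a quotient of $\wedge^{p+1}V\otimes\pi_*(\J^\mu((t-1)H))$. By \eqref{eq:push},
\begin{equation}\label{eq:vanish}
H^1(\PP^1,\V_\mu(-x))=0\qquad\text{for }x\le K_0+\mu.
\end{equation}
In particular $H^1(\Sigma,E(t)|_\Sigma)=0$.

The space $R$ is dual to the cokernel of the restriction map from $H^0(\PP^d,E(t))$ to $\bigoplus_iH^0(E(t)|_{L_i})$. For large $t$ every section of $E(t)|_\Sigma$ extends to $\PP^d$. So this cokernel is
$$H^1\big(\Sigma,E|_\Sigma(tH-KF)\big)=H^1\big(\V_0(-K)\big)=H^1\big((\V_0/\V_\kappa)(-K)\big),$$
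where the last equality is \eqref{eq:vanish} with $\mu=\kappa$. This does not depend on the fibers, and it is zero for $\kappa=0$.

By the vanishing of the higher direct images, $\V_j/\V_{j+1}\cong E(t)|_C\otimes\OO_{\PP^1}(j)^{c_j}$ for $j<\kappa$. Thus by \eqref{eq:split} the bundle $(\V_0/\V_\kappa)(-K)$ has a filtration with quotients
$$\bigoplus_{i=1}^\rho\OO(e_i+j-\kappa-1)^{c_j},\qquad 0\le j<\kappa.$$
For $\kappa=1$ there is one summand of degree $-2$ and the others have degree at least $-1$, so $s(1)=1$. In general, $h^1$ is at least minus the Euler characteristic, and at most the sum of the $h^1$'s of the quotients. This gives
$$\rho\sum_{j<\kappa}c_j(\kappa-j-p)\ \le\ s(\kappa)\ \le\ \rho\sum_{j<\kappa}c_j(\kappa-j).$$
Since $\sum_{j<\kappa}c_j=\binom{\kappa+a-1}{a}$ and $\sum_{j<\kappa}c_j(\kappa-j)=\binom{\kappa+a}{a+1}$, the estimate follows.
\end{proof}

\subsection{Switches}
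We now move the first $\kappa$ fibers off the scroll, in two different directions.

\begin{lemma}\label{lem:switch}
Let $t$ be large, $1\le\kappa\le t/2$ and $K=K_0+\kappa$. There is a family $\B_\kappa$ of weight $Kw_a$ that has a switch of width $s(\kappa)$, and all of whose points are limits of direct sums of $K$ subspaces from $\LL_a$.
\end{lemma}

\begin{proof}
An element $\xi$ of the Lie algebra $\gf$ of $G$ defines a vector field on $\PP^d$. Differentiating along it and restricting to $\Sigma$ gives an $\OO$-linear map $\delta_\xi:\I_\Sigma\to\OO_\Sigma$. By the Leibniz rule, the action of $\xi$ on sections of $E(t)$ satisfies
$$(\xi f)|_\Sigma=(\delta_\xi\otimes1)(f)\qquad\text{for }f\in H^0(\I_\Sigma\otimes E(t)).$$

The $\delta_\xi$ generate the normal bundle of $\Sigma$, which has rank $d-a-1$. At a given point, linear dependence of $\delta_\xi$ and $\delta_{\xi'}$ is thus a condition of codimension $d-a-2>a$ on $(\xi,\xi')$. So we can fix $\xi,\xi'$, independently of $t$, such that
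$$(\delta_\xi,\delta_{\xi'}):\I_\Sigma\to\OO_\Sigma^2$$
is surjective at every point of some fiber. It is then surjective outside finitely many fibers, and we choose $L_1,\dots,L_K$ different from those.

Let $\K\subset\OO_\Sigma^2$ be the image. For large $t$, Serre vanishing shows that $H^0(\I_\Sigma\otimes E(t))\to H^0(\K\otimes E(t))$ is surjective. Also $tH-\kappa F=(t-\kappa)H+\kappa(H-F)$ with $t-\kappa\ge t/2$, so Proposition \ref{prp:Fujita} gives $H^1(\K\otimes E|_\Sigma(tH-\kappa F))=0$. Since $\K=\OO_\Sigma^2$ near the $L_i$, the map
\begin{equation}\label{eq:jets}
H^0(\I_\Sigma\otimes E(t))\to\bigoplus_{i=1}^\kappa H^0(E(t)|_{L_i})^2,\qquad f\mapsto\big((\xi f)|_{L_i},(\xi'f)|_{L_i}\big)_i
\end{equation}
is surjective.

Set $A=\sum_{i=1}^K\langle L_i\rangle$, of dimension $Kw_a-s(\kappa)$. For $\lambda\in R$ set $\sigma(\lambda)=\lambda_1+\dots+\lambda_\kappa$. We claim that
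\begin{equation}\label{eq:inj}
R\oplus R\to M/A,\qquad(\lambda,\lambda')\mapsto\eta\,\sigma(\lambda)+\eta'\sigma(\lambda')
\end{equation}
is injective for $(\eta,\eta')=(\xi,\xi')$. Indeed, $A$ annihilates $H^0(\I_\Sigma\otimes E(t))$. So an element of the kernel satisfies
$$\sum_{i=1}^\kappa\big(\lambda_i(\xi f)+\lambda'_i(\xi'f)\big)=0\qquad\text{for all }f\in H^0(\I_\Sigma\otimes E(t)).$$
The surjectivity of \eqref{eq:jets} gives $\lambda_i=\lambda_i'=0$ for $i\le\kappa$. Then $\lambda$ and $\lambda'$ are relations among $K_0$ fibers, and they vanish because $s(0)=0$.

Hence \eqref{eq:inj} is injective for $(\eta,\eta')$ in a dense open set $U\subset\gf^2$, stable under the exchange of the factors. For such a pair the spaces
$$B_\eta=A+\eta\,\sigma(R),\qquad B_{\eta'}=A+\eta'\sigma(R)$$
have dimension $Kw_a$ and intersect in $A$. Take the closure of the set of pairs $(gB_\eta,gB_{\eta'})$ with $g\in G$ and $(\eta,\eta')\in U$. Its projection is a family $\B_\kappa$, and it is a switch of width $s(\kappa)$ for this family.

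It remains to exhibit $B_\eta$ as a limit; the statement for all points of $\B_\kappa$ then follows by translating and taking the closure. Let $g_\varepsilon=1+\varepsilon\eta$, which lies in $G$ for $\varepsilon$ near $0$, and set
$$T_\varepsilon=\sum_{i\le\kappa}g_\varepsilon\langle L_i\rangle+\sum_{i>\kappa}\langle L_i\rangle.$$
For general $\varepsilon$ this space has constant dimension, at most $Kw_a$. Its limit in the Grassmannian as $\varepsilon\to0$ contains $A$. For $\lambda\in R$ we have $\sigma(\lambda)=-\sum_{i>\kappa}\lambda_i$, so $T_\varepsilon$ contains $(g_\varepsilon\sigma(\lambda)-\sigma(\lambda))/\varepsilon$, and the limit contains $\eta\,\sigma(\lambda)$. Thus the limit contains $B_\eta$, which has dimension $Kw_a$. It follows that the sum $T_\varepsilon$ is direct for general $\varepsilon$ and tends to $B_\eta$.
\end{proof}

\subsection{Finishing the Proof of Theorem \ref{thm:forms}}\label{section:finish}
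Set $b=\lfloor(d-3)/2\rfloor$, and let $n_a$ be the number of components of $X$ of dimension $a$. The components $X_i$ are pairwise disjoint, so the restriction map is dual to $\bigoplus_i\langle X_i\rangle\to M$. We must show that, for large $t$, the system with packets $(\LL_a,n_a)$, $0\le a\le b$, is not defective. Suppose that it is.

If its weight is less than $w_d/2$, we add members from $\LL_0$ until the weight lies in $[w_d/2,w_d)$. The system stays dependent, and it is not spanning because its weight is less than $\dim M$. So we may assume that the weight is at least $w_d/2$. Then some $a\le b$ has $n_aw_a\ge w_d/(2b+2)$, and therefore $n_a\gtrsim t^{d-a}$.

For this $a$ set $\ell=2a+1$ and
$$\kappa_j=\lfloor t^{j/(2a+2)}\rfloor,\qquad s_j=s(\kappa_j)\qquad(0\le j\le\ell).$$
For large $t$ we have $\kappa_j\le t/2$ and $K_0+\kappa_j\le(d+1)t$. By Lemma \ref{lem:relations}, $s_0=1$ and $s_j\asymp t^{j/2}$. Set
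$$m=\left\lfloor\frac{n_a}{(\ell+1)(d+1)t}\right\rfloor\gtrsim t^{d-a-1}.$$
For each $j$ we remove $m(K_0+\kappa_j)$ members from the packet of $\LL_a$ and add the packet $(\B_{\kappa_j},m)$. This preserves the weight of the system. By Lemma \ref{lem:switch} and semicontinuity, it does not increase the dimension of the sum of a general realization. So the new system is defective.

The new system has at most $h=3b+3$ packets, and its families have weight at most $W=(d+1)t\,w_b\asymp t^{b+1}$. For $j<\ell$ we have
$$\frac{m\,s_j}{Ws_{j+1}}\gtrsim t^{\,d-a-b-5/2},\qquad\text{while}\qquad\frac{m\,s_\ell}{W^2}\gtrsim t^{\,d-2b-5/2}.$$
Both exponents are at least $1/2$, because $d\ge2b+3$. For large $t$ this contradicts Theorem \ref{thm:criterion}. Only finitely many pairs $(p,a)$ occur, so the bound on $t$ depends only on $d$. \qed

\section{Proof of Theorem \ref{thm:criterion}}\label{section:criterion}

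In this section $M$ is any finite-dimensional irreducible representation of a connected algebraic group $G$.

\subsection{Stationarity}
A defective system with a large gap stays defective under suitable changes in the sizes of its packets.

\begin{lemma}\label{lem:chain}
Let $\Sy$ be a defective system of at most $h$ packets, with families of weight at most $W$. Suppose $\gamma(\Sy)>(s+1)hW$ for an integer $s\ge0$. Then there are defective systems $\Sy_0,\dots,\Sy_{s+1}$ such that
\begin{enumerate}
\item each $\Sy_j$ arises from $\Sy$ by changing the size of each packet by at most $s+1$;
\item $\Sy_{j+1}$ arises from $\Sy_j$ by adding one member to every packet of $\Sy_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $w(\Sy)<\dim M$, form $\Sy_j$ by adding $j$ members to every packet. This system is dependent because it contains $\Sy$. It is not spanning because its weight is less than $\dim M$.

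If $w(\Sy)>\dim M$, form $\Sy_j$ by deleting the packets of size at most $s+1$ and removing $s+1-j$ members from each of the others. This system is not spanning because it is contained in $\Sy$. It is dependent because its weight exceeds $\dim M$.
\end{proof}

The next lemma is a relative form of the stationarity argument of \cite{Adl,Nen,BC1,BC2}.

\begin{lemma}\label{lem:stationary}
Let $\Sy_0,\dots,\Sy_{s+1}$ be as in Lemma \ref{lem:chain}, and fix a packet of $\Sy_0$, with family $\B$. Let $Y$ be an irreducible variety parametrizing pairs of subspaces $A_y\subset B_y$ of constant dimensions, such that $\dim B_y/A_y\le s$ and $y\mapsto B_y$ is a dominant map to $\B$. In a general realization of $\Sy_j$, let $B_y$ be the first member of the fixed packet, and let $T_j$ be the sum of all other members of the system. Then for some $j\ge1$ the subspace
$$Q_j=B_y\cap(A_y+T_j),$$
viewed as a rational function of $y$ and of the other members, depends only on $y$.
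\end{lemma}

\begin{proof}
A general realization of $\Sy_{s+1}$ gives general realizations of all the $\Sy_j$, by omitting the last members of each packet. Then
$$A_y\subset Q_0\subset Q_1\subset\dots\subset Q_{s+1}\subset B_y,$$
so $Q_{j-1}=Q_j$ for some $j\ge 1$. Thus the rational map $Q_j$ does not depend on the last member of any packet of $\Sy_j$. It is also symmetric in the members of each packet, $B_y$ excluded. Hence it depends on none of them.
\end{proof}

We first recover, in the form that we need, the bound of \cite{BC1,BC2}.

\begin{proposition}\label{prp:window}
A defective system of at most $h$ packets, with families of weight at most $W$, has gap at most $(W+1)hW$.
\end{proposition}

\begin{proof}
Otherwise Lemma \ref{lem:chain} applies with $s=W$. Since $\Sy_0$ is dependent, it has a packet, with family $\B$ say, whose first member intersects the sum of the other members of the system non-trivially. Apply Lemma \ref{lem:stationary} to this packet, with $Y=\B$ and $A_y=0$. We obtain a $j$ such that the non-zero space $Q(B)=B\cap T_j$ depends only on $B$.

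The rational map $B\mapsto Q(B)$ is $G$-equivariant. So its values on its domain of definition span a non-zero subrepresentation, which must be $M$. Now fix the other members of $\Sy_j$ in general position. The inclusion $Q(B)\subset T_j$ holds for general $B$ and is a closed condition, so it holds on the whole domain of $Q$. Hence $T_j=M$, although $\Sy_j$ is not spanning.
\end{proof}

\subsection{Enlarging the Gap}
The following is the key step.

\begin{proposition}\label{prp:amplify}
Let $\Sy$ be a defective system of at most $h$ packets, with families of weight at most $W$. Let $(\B,m)$ be one of its packets, where $\B$ has a switch of width $s$ and $m\ge2(s+1)$. Suppose that
$$s=1\qquad\text{or}\qquad\gamma(\Sy)>(s+1)hW.$$
Then there is a defective system with gap at least $ms/4$. It arises from $\Sy$ by changing the size of each packet by at most $s+1$, and replacing the family of the given packet by one of at most twice its weight.
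\end{proposition}

\begin{proof}
Let $Y$ be the dense open subset of the switch on which $\dim B/(B\cap B')=s$. For $y=(B,B')\in Y$ set $B_y=B$, $A_y=B\cap B'$ and $\bar y=(B',B)$. Then $y\mapsto\bar y$ is an involution of $Y$, and $A_{\bar y}=A_y$.

We first find a defective system $\Sy'$, differing from $\Sy$ by at most $s+1$ in the size of each packet, for which
$$Q(y)=B_y\cap(A_y+T)$$
depends only on $y$. Here $T$ is the sum of the members other than $B_y$ in a general realization of $\Sy'$. If $s=1$ we take $\Sy'=\Sy$, since then the intersection is either generically $A_y$ or generically $B_y$. Otherwise Lemmas \ref{lem:chain} and \ref{lem:stationary} provide $\Sy'$. In both cases $Q$ is a $G$-equivariant rational map on $Y$. Set $q=\dim Q(y)/A_y$, and let $m'\ge m/2$ be the size of the given packet in $\Sy'$.

Take general points $y_1,\dots,y_{m'}$ of $Y$ and general members for the other packets. With $B_i=B_{y_i}$ this is a general realization of $\Sy'$. Let $T^{(i)}$ be the sum of its members other than $B_i$. Both $y_i$ and $\bar y_i$ are general with respect to those members, so
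\begin{equation}\label{eq:Q}
Q(y_i)=B_i\cap(A_{y_i}+T^{(i)}),\qquad Q(\bar y_i)\subset A_{y_i}+T^{(i)}\subset B_i+T^{(i)}.
\end{equation}
We modify the realization in two ways.

First, replace every $B_i$ by its subspace $Q(y_i)$. The sum of the members is still different from $M$. In any relation among the old members, the component in $B_i$ lies in $B_i\cap T^{(i)}$, and hence in $Q(y_i)$ by \eqref{eq:Q}. So every such relation survives, and the new sum is not direct.

Second, replace every $B_i$ by the larger space $B_i+Q(\bar y_i)$. The sum of the members is still not direct. By \eqref{eq:Q} it is the same subspace as before, so it is different from $M$. Since $A_{y_i}\subset Q(\bar y_i)\subset B_{\bar y_i}$, we have $B_i\cap Q(\bar y_i)=A_{y_i}$. Thus the dimension of $B_i$ has grown by $q$.

The closures of the images of the equivariant rational maps $y\mapsto Q(y)$ and $y\mapsto B_y+Q(\bar y)$ are families. As the $y_i$ are general, the two modifications are general realizations of two systems $\Sy^-$ and $\Sy^+$, and we have shown that both are defective. Their weights are
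$$w(\Sy^-)=w(\Sy')-m'(s-q),\qquad w(\Sy^+)=w(\Sy')+m'q.$$
These differ by $m's$, so one of the two systems has gap at least $m's/2\ge ms/4$.
\end{proof}

\subsection{Finishing the Proof of Theorem \ref{thm:criterion}}
Multiplying the $\ell+1$ inequalities of the hypothesis gives $m>32hW$. Suppose that $\Sy$ is defective. We apply Proposition \ref{prp:amplify}, with $2W$ in place of $W$, to the distinguished packets in the order $j=0,\dots,\ell$.

The family of each packet is replaced at most once. So all systems that occur have at most $h$ packets, with families of weight at most $2W$. Since $s_j\le W$ for $j\le\ell$ and $\ell+1\le h$, the size of a packet changes in total by at most $\sum_{j\le\ell}(s_j+1)\le2hW$. Hence, when its turn comes, the $j$-th distinguished packet has size at least $m/2\ge2(s_j+1)$.

Step $0$ is allowed because $s_0=1$. Step $j$ produces a defective system with gap at least
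$$\frac{m\,s_j}{8}>4hWs_{j+1}\ge(s_{j+1}+1)\,h\,(2W).$$
For $j<\ell$ this allows step $j+1$. For $j=\ell$ it contradicts Proposition \ref{prp:window}, because $s_{\ell+1}=2W$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{section:main}

The components of $X$ are disjoint, so $P$ is the Hilbert polynomial of $I_X$, and $H^i(\I_X(t))=0$ for $i\ge2$ and $t\ge0$. From $P(\alpha)>0$ we get $\binom{\alpha+d}{d}>n$. We can therefore choose $n_0$, depending only on $d$, so that $\alpha\ge\max\{t_0,d\}$.

Apply Theorem \ref{thm:forms} with $p=d$ and $t=\alpha,\alpha+1$, that is, to the bundles $\OO(\alpha-1)$ and $\OO(\alpha)$. Since $P(\alpha-1)\le0<P(\alpha)$, we obtain
$$[I_X]_{\alpha-1}=0,\qquad h^1(\I_X(\alpha-1))=-P(\alpha-1),\qquad H^1(\I_X(\alpha))=0.$$
Hence $\alpha\le\reg(X)\le\alpha+1$, and $\reg(X)=\alpha$ exactly when $P(\alpha-1)=0$. Moreover, $\HF(I_X,t)$ equals $0$ for $t<\alpha$ and $P(t)$ for $t\ge\alpha$. This proves the assertions on the regularity and the Hilbert function.

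It also follows that $\beta_{i,j}=\beta_{i,j}(I_X)$ vanishes unless $j-i\in\{\alpha,\alpha+1\}$, and that $\beta_{0,\alpha}=P(\alpha)=\chi_0$. As $I_X$ is saturated, $\beta_{i,j}=0$ for $i\ge d$.

Fix $1\le p\le d$ and let $E=\Omega^p_{\PP^d}(p)$. The Betti numbers in degree $\alpha+p$ are the dimensions of the homology of the Koszul complex
$$0\to\wedge^pV\otimes[I_X]_\alpha\to\wedge^{p-1}V\otimes[I_X]_{\alpha+1}\to\dots\to[I_X]_{\alpha+p}\to0.$$
Only the first two terms can carry homology, so taking the Euler characteristic gives
$$\beta_{p,\alpha+p}-\beta_{p-1,\alpha+p}=\chi_p.$$
Tensoring \eqref{eq:right} with $\I_X(\alpha)$ shows that the homology at the first term is $H^0(\I_X\otimes E(\alpha))$, and that
$$\chi_p=\chi(\I_X\otimes E(\alpha))=h^0(E(\alpha))-h^0(E(\alpha)|_X),$$
where the last equality uses \S\ref{section:forms-prelim}. Theorem \ref{thm:forms} now gives $\beta_{p,\alpha+p}=\max\{\chi_p,0\}$, and therefore $\beta_{p-1,\alpha+p}=\max\{-\chi_p,0\}$. These are the asserted Betti numbers. \qed

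\end{document}
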